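\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Per}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}

\title[Unit density under a small random pressure]{Unit density of multi-phase Brakke flows\\ under an arbitrarily small random pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an arbitrarily small random pressure removes higher multiplicities from multi-phase mean curvature flow. The pressure is constant in space, bounded by any prescribed constant, and zero outside a set of times of arbitrarily small density. In every dimension, for any number of grains, and from any partition of finite perimeter, we construct a canonical Brakke flow driven by this pressure. We prove that every such flow which obeys the comparison principle for single grains and does not anticipate the noise has, almost surely, unit density at almost every time. It is therefore a BV solution with the sharp energy inequality, and it is regular almost everywhere. No convergence of energies is assumed.
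\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The interfaces of a partition of space into grains lose area fastest when they move with velocity equal to their mean curvature vector. This \emph{multi-phase mean curvature flow} (MCF) is the classical model for the annealing of a polycrystal. Grains vanish and change neighbors in finite time, so a global theory needs weak solutions. The two main notions are the Brakke flows of \cite{Brakke} and the BV solutions of \cite{LS,LO}. Building on \cite{KimTone}, Stuvard and Tonegawa \cite{ST} constructed from any closed rectifiable datum a \emph{canonical} Brakke flow: one which carries a family of grains whose boundaries move with the mean curvature of the varifolds.

Several sheets of a canonical flow may coincide. If they do not, the flow is a BV solution and it is regular almost everywhere. If they do, neither conclusion is available. The same obstruction appears in \cite{LS,LO,LauxSimon} as the hypothesis that the energies of the approximations converge to the area of the limit interface. Removing it is a central problem of the theory.

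\smallskip

The purpose of this paper is to show that the obstruction does not survive an arbitrarily small random perturbation. We give the grain $E_i$ a pressure $p_i(t)$, so that the interface between $E_i$ and $E_j$ moves with velocity
\begin{equation}\label{law}
v=h+(p_i-p_j)\,\nu_i .
\end{equation}
Here $h$ is the mean curvature vector and $\nu_i$ is the outer normal of $E_i$. Our solutions are canonical Brakke flows for \eqref{law} in which each grain stays ahead of smooth barriers placed inside it. We call them \emph{admissible}. The precise statements are in Section \ref{s:main}, and they can be summarized as follows.

\begin{theoremA}
Let $n\ge1$, $N\ge2$, $a>0$ and $0<\eps\le\frac12$. There is a random function $p\colon[0,\infty)\to\{0,ae_1,\dots,ae_N\}$, with $\mathbb P(p(t)\ne0)<\eps$ for every $t$, such that the following holds for every partition of the flat $(n+1)$-dimensional torus into $N$ sets of finite perimeter.
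\begin{itemize}
\item[(a)] There is a global admissible flow $(V_t,E_1(t),\dots,E_N(t))$ with pressure $p$ which starts from this partition and does not anticipate the noise.
\item[(b)] Every such flow satisfies, almost surely,
\[
\|V_t\|=\Ha^n\mres\textstyle\bigcup_{i=1}^N\pa^*E_i(t)\qquad\text{for a.e. }t\ge0 .
\]
\item[(c)] Almost surely, the grains are a BV solution of \eqref{law} with the sharp energy inequality. For any $\zeta<1$, the flow is of class $C^{1,\zeta}$ near $\Ha^n$-a.e.\ point of almost every time slice.
\end{itemize}
\end{theoremA}

The noise does not depend on the datum, and there is no restriction on the dimension, the topology or the density ratios of the datum. Part (b) concerns all flows in the class, not only the one we construct. We stress that Theorem A does \emph{not} settle the case $p\equiv0$. The set of times at which the pressure acts has small measure, but it is dense, and our estimates are lost when it is removed.

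\smallskip

The proof has a deterministic part and a probabilistic part. Suppose that only $E_i$ has pressure $a$. By comparison, its boundary advances with speed at least $h\cdot\nu_i+a$. A stack of $\theta$ coincident sheets on this boundary receives the total force $a$, so it moves with speed $h\cdot\nu_i+a/\theta$. If $\theta>1$ the two statements conflict, and the stack must lose a definite amount of mass, however short the pulse of pressure is. This says nothing about the other grains. Nor is it enough to favor each grain in turn on a fixed schedule, because the multiplicities might be absent exactly when the pulses begin. We therefore start the pulses at Poisson times, which sample the flow without bias. Since their rate is infinite and the mass is finite, multiplicities can occur only on a null set of times.

\smallskip

We now turn to earlier work. For two phases, the comparison principle provides a different kind of genericity: almost every level set of the level set flow is a unit density Brakke flow \cite{ES4} and a BV solution \cite{UL}. See \cite{ADMS} for anisotropic flows under a non-fattening assumption, and \cite{BK} for multiplicity one for smooth embedded surfaces in $\R^3$. Noise is known to select solutions past fattening \cite{DLN,SY}. These results have no analogue for three or more grains, where solutions are not ordered. Among the recent unconditional convergence theorems, De Gennaro and Stuvard \cite{DS} show that two-phase flat flows are canonical Brakke flows, of unit density when the initial entropy is below $2$. Laux and Takasao \cite{LT} obtain multi-phase Brakke flows from an Allen--Cahn system and leave unit density open. In \cite{ST}, unit density is proved for a short time if the initial density ratios are below $2$.

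That a forcing term can be incompatible with higher multiplicity is known in the elliptic theory, from Sch\"atzle \cite{Sch01}, R\"oger and Tonegawa \cite{RT}, and Zhou's proof of multiplicity one for min-max hypersurfaces \cite{Zhou}. Our existence proof adapts Ilmanen's elliptic regularization \cite{Ilm}, which was applied to clusters in \cite{SW} and shown to give canonical flows in \cite{Tas1}. Comparison of one grain with a two-phase flow was used for minimizing movements in \cite{BKh}. To our knowledge, the collapse estimate of Theorem \ref{t:collapse} and its combination with Poisson sampling are new.

\section{Notation and main results}

\subsection{Basic notation}
We write $\T=\R^{n+1}/\mathbb Z^{n+1}$, $\R^+=[0,\infty)$ and $x=(x',x_{n+1})$. Closed balls are denoted $B_r(x)$, and $B_r=B_r(0)$. Objects on $\T$ are identified with their periodic lifts.

A \emph{partition} is an $N$-tuple $\chi=(\chi_1,\dots,\chi_N)$ of indicator functions of sets $E_i$ of locally finite perimeter, with $\sum_i\chi_i=1$. Its perimeter measure is
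\[
\Per_\chi:=\tfrac12\textstyle\sum_i|\nabla\chi_i|=\Ha^n\mres\bigcup_i\pa^*E_i .
\]
Let $E_i^{(1)}$ be the set of points where $E_i$ has density one. By \cite[Theorem 4.17]{AFP}, $\Ha^n$-a.e.\ point lies in some $E_i^{(1)}$ or in exactly two of the reduced boundaries.

For an integral varifold $V$, the generalized mean curvature is defined by $\int\dv_SX\,dV=-\int h\cdot X\,d\|V\|$. It is orthogonal to the tangent plane $T_xV$ almost everywhere \cite[Chapter 5]{Brakke}. We write $\Delta_Vg(x)$ for the trace of $\nabla^2g(x)$ on $T_xV$. We will need the following consequence of theorems of Menne and Sch\"atzle.

\begin{lemma}\label{l:second}
Let $V$ be an integral $n$-varifold in $\T$ with $h\in L^2(\|V\|)$. For $\|V\|$-a.e.\ $x_0$, in orthonormal coordinates centered at $x_0$ with $T_{x_0}V=\{x_{n+1}=0\}$, there is a quadratic form $q$ such that
\begin{equation}\label{second}
\int_{B_r}|x_{n+1}-q(x')|\,d\|V\|=o(r^{n+2})\qquad\text{as }r\to0 .
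\end{equation}
\end{lemma}

\begin{proof}
By \cite[Theorem 4.8]{Menne}, countably many $C^2$ hypersurfaces cover $\|V\|$-almost all of $\T$. For such a varifold with $h\in L^2$, \cite[Theorem 3.1]{Sch09} gives $\int_{B_r}x_{n+1}^2\,d\|V\|=O(r^{n+4})$ at a.e.\ $x_0$. Almost every $x_0$ lies on one of the hypersurfaces $\Sigma$, with $\|V\|(B_r\setminus\Sigma)=o(r^n)$. Let $q$ be the second order Taylor polynomial of $\Sigma$. The integrand in \eqref{second} is $o(r^2)$ on $\Sigma$. The integral off $\Sigma$ is $o(r^{n+2})$ by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Canonical and admissible flows}
Fix $a>0$. A \emph{pressure} is a measurable function $p\colon\R^+\to[0,a]^N$. In the next definition $M$ is $\T$ or $\R^{n+1}$. We will also use it for $M=\T\times(0,\infty)$, with $n+1$ in place of $n$.

\begin{definition}[Canonical flow]\label{d:can}
A family $(\mu_t,\chi(t))_{t\ge0}$ of Radon measures and partitions of $M$ is a \emph{canonical flow with pressure $p$} if the following hold, where $d\mu=d\mu_t\,dt$.
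\begin{itemize}
\item[(a)] The map $t\mapsto\chi(t)$ is continuous in $L^1_{\rm loc}$, the measures $\mu_t$ are locally bounded on bounded time intervals, and $\Per_{\chi(t)}\le\mu_t$ for every $t$. For a.e.\ $t$, $\mu_t$ is the weight of an integral $n$-varifold $V_t$ with mean curvature $h$, and $h\in L^2_{\rm loc}(\mu)$. We set
\begin{equation}\label{force}
f\mu_t:=-\textstyle\sum_ip_i(t)\nabla\chi_i(t),\qquad v:=h+f .
\end{equation}
\item[(b)] For $0\le t_1<t_2$ and $0\le\phi\in C^1_c(M\times\R^+)$,
\begin{equation}\label{brakke}
\int\phi\,d\mu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big\{(\nabla\phi-\phi h)\cdot v+\pa_t\phi\big\}\,d\mu_t\,dt .
\end{equation}
\item[(c)] For every $i$, in the sense of distributions on $M\times(0,\infty)$,
\begin{equation}\label{transport}
\pa_t\chi_i+v\cdot\nabla\chi_i=0 .
\end{equation}
\end{itemize}
\end{definition}

For $p=0$ these are Brakke's inequality and the volume identity of \cite{ST}. The field $f$ is normal to $V_t$ and $|f|\le a$. Since $-h\cdot v\le a^2/4$, for $M=\T$ the function
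\begin{equation}\label{mass}
\mathcal M(t):=e^{-a^2t/4}\mu_t(\T)\qquad\text{is nonincreasing.}
\end{equation}
By \eqref{brakke}, the left limits $\mu_{t-}$ exist for $t>0$, and they equal $\mu_t$ except at countably many times. Replacing $\mu_t$ by $\mu_{t-}$ preserves (a)--(c).

By (a) and (c), $\chi$ is constant on every connected open subset of space-time where $\mu$ vanishes. Let $O_i$ be the largest open subset of $M\times(0,\infty)$ on which $\mu=0$ and $\chi_i=1$ a.e. Set
\[
\gamma_i(t):=p_i(t)-\max_{j\ne i}p_j(t).
\]
A \emph{barrier for the grain $i$} consists of a cylinder $C=\{|x'|\le\varrho,\ |x_{n+1}|\le\varrho\}$ in some orthonormal coordinates on $\T$, with $\varrho<1/4$, a quadratic polynomial $Q(x')$, and a Lipschitz function $\beta$ on an interval $[t_1,t_2]\subset(0,\infty)$, such that
\begin{equation}\label{barrier}
\frac{\beta'(t)}{\sqrt{1+|\nabla Q|^2}}\ge\dv\frac{\nabla Q}{\sqrt{1+|\nabla Q|^2}}-\gamma_i(t)\qquad\text{for $|x'|\le\varrho$ and a.e.\ }t .
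\end{equation}
We identify it with the set $K=\{(x,t)\in C\times[t_1,t_2]:x_{n+1}\ge Q(x')+\beta(t)\}$. Its parabolic boundary $\pa_{\rm par}K$ consists of the points of $K$ with $t=t_1$ or $x\in\pa C$.

\begin{definition}[Admissible flow]\label{d:adm}
A canonical flow in $\T$ is \emph{admissible} if, for every $i$ and every barrier $K$ for the grain $i$, the inclusion $\pa_{\rm par}K\subset O_i$ implies $\operatorname{int}K\subset O_i$.
\end{definition}

For classical solutions of \eqref{law} this is the maximum principle, because a grain cannot be touched from inside by a smooth surface at a junction.

\subsection{Main results}\label{s:main}
We first describe the noise. Fix $0<\eps\le\frac12$. For $k\ge1$ let $\tau_k:=\eps2^{-k^2}$, and let $i(k)\in\{1,\dots,N\}$ be congruent to $k$ modulo $N$. Let $\Pi=(\Pi_k)_{k\ge1}$ be independent Poisson point processes on $(0,\infty)$, where $\Pi_k$ has intensity $k$. The level $k$ is \emph{active} at time $t$ if $\Pi_k$ meets $(t-\tau_k,t]$. We have $\sum_kk\tau_k<\eps$. Hence, almost surely, only finitely many levels are active at a.e.\ time. We define
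\begin{equation}\label{noise}
p(t):=\begin{cases}a\,e_{i(k)}&\text{if $k$ is the highest level active at $t$,}\\0&\text{if no level is active at $t$.}\end{cases}
\end{equation}
In particular $\mathbb P(p(t)\ne0)<\eps$.

\begin{definition}\label{d:sol}
A \emph{non-anticipating solution} is a random admissible flow with the pressure \eqref{noise}, defined on a probability space which carries $\Pi$. We require that $(\mu_0,\chi(0))$ be deterministic, that $t\mapsto\mu_t$ be left-continuous, and that for every $t$ the restriction of $\Pi$ to $(t,\infty)$ be independent of
\[
\mathcal F_t:=\sigma\big(\Pi|_{(0,t]},\ (\mu_s,\chi(s))_{s\le t}\big).
\]
\end{definition}

This is the usual notion of weak solution of a stochastic equation.

\begin{theorem}\label{t:exist}
For every partition $\chi^0$ of $\T$ there is a non-anticipating solution with $\chi(0)=\chi^0$ and $\mu_0=\Per_{\chi^0}$.
\end{theorem}

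\begin{theorem}\label{t:unit}
Every non-anticipating solution satisfies, almost surely, $\mu_t=\Per_{\chi(t)}$ for a.e.\ $t\ge0$.
\end{theorem}

\begin{corollary}\label{c:BV}
Consider a non-anticipating solution with $\mu_0=\Per_{\chi(0)}$. Almost surely the following hold.
\begin{itemize}
\item[(1)] The grains are a BV solution. That is, they satisfy \eqref{transport}, and for a.e.\ $t$ and all $X\in C^1(\T;\R^{n+1})$,
\[
\int(\dv X-\nu\cdot\nabla X\,\nu)\,d\Per_{\chi(t)}=-\int v\cdot X\,d\Per_{\chi(t)}+\sum_ip_i(t)\int_{E_i(t)}\dv X\,dx ,
\]
where $\nu$ is a unit normal to the interface.
\item[(2)] For $t_1=0$ and for a.e.\ $t_1>0$, and for all $t_2>t_1$,
\[
\Per_{\chi(t_2)}(\T)+\int_{t_1}^{t_2}\!\!\int|v|^2\,d\Per_{\chi(t)}\,dt\le\Per_{\chi(t_1)}(\T)+\sum_i\int_{t_1}^{t_2}p_i\,\frac{d}{dt}|E_i(t)|\,dt .
\]
\item[(3)] Let $\zeta\in(0,1)$. For a.e.\ $t$ and $\Ha^n$-a.e.\ $x\in\spt\mu_t$, the support of the flow is a parabolic $C^{1,\zeta}$ graph in a space-time neighborhood of $(x,t)$.
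\end{itemize}
\end{corollary}

Together these results give Theorem A. Theorem \ref{t:unit} rests on the following deterministic statement. It says that a pulse of pressure on $E_i$, however short, destroys a definite amount of mass unless $E_i$ is already free of multiplicities.

\begin{theorem}\label{t:collapse}
Let $V$ be an integral varifold in $\T$ with $h\in L^2(\|V\|)$, let $\chi^0$ be a partition with grains $E_1,\dots,E_N$, and fix $i$. Suppose that there are admissible flows $(\mu^k_t,\chi^k(t))$ with pressures $p^k$, all starting from $(\|V\|,\chi^0)$, and times $t_k\to0^+$, such that
\begin{equation}\label{hyp}
\frac1{t_k}\int_0^{t_k}|p^k-ae_i|\,dt\to0,\qquad\mu^k_{t_k}(\T)\to\|V\|(\T).
\end{equation}
Then $\|V\|\mres(E_i^{(1)}\cup\pa^*E_i)=\Ha^n\mres\pa^*E_i$.
\end{theorem}

\subsection{Outline of the proofs and plan of the paper}
Section \ref{s:comp} contains a weighted monotonicity formula and a compactness theorem for admissible flows. In Section \ref{s:exist} we construct flows with constant pressure by elliptic regularization, join them in time, and pass to the limit in law. This proves Theorem \ref{t:exist}. Section \ref{s:collapse} proves Theorem \ref{t:collapse} by a blow-up in which heights are measured on the scale of time. Section \ref{s:unit} proves Theorem \ref{t:unit} and Corollary \ref{c:BV}. Section \ref{s:final} discusses the hypotheses and what remains open.

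\section{Monotonicity and compactness}\label{s:comp}

\subsection{A weighted monotonicity formula}
For $t<s$ let
\[
\rho_{(y,s)}(x,t):=(4\pi(s-t))^{-n/2}\exp\big(-|x-y|^2/4(s-t)\big).
\]
Call $(y,s)$ a \emph{flat point} if $s>0$ and $\mu_s$ is integral and has a tangent plane of multiplicity at least one at $y$. Flat points are dense in $\spt\mu$. The next lemma is the weighted form of Huisken's formula (see \cite[Chapter 4]{Ecker}), with a forcing term.

\begin{lemma}\label{l:mono}
Consider a canonical flow in Euclidean coordinates, and let $g\ge0$ be a $C^2$ function compactly supported in space. For the lift of a flow in $\T$ it suffices that $g$ and its derivatives grow polynomially. Put $\rho=\rho_{(y,s)}$ and
\[
\mathcal Lg:=\pa_tg-\Delta_{V_t}g+\nabla g\cdot f+\tfrac{a^2}4g .
\]
Then for $t_1<t_2<s$,
\begin{equation}\label{mono}
\int g\rho\,d\mu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\rho\,\mathcal Lg\,d\mu_t\,dt .
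\end{equation}
If $(y,s)$ is a flat point, then
\begin{equation}\label{mean}
g(y,s)\le\int g\rho\,d\mu_{t_1}+\int_{t_1}^{s}\!\int\rho\,(\mathcal Lg)^+\,d\mu_t\,dt .
\end{equation}
For the lift of a flow in $\T$, and for $j\ge0$ and $t<s$,
\begin{equation}\label{moment}
\int|x-y|^j\rho_{(y,s)}(x,t)\,d\mu_t\le C_j\,(s-t)^{j/2}e^{a^2t/4}\int\rho_{(y,2s-t)}(x,0)\,d\mu_0 .
\end{equation}
\end{lemma}

\begin{proof}
Use \eqref{brakke} with $\phi=g\rho$. For lifts this is allowed, since their mass grows polynomially. Let $\nabla^\top$ and $\nabla^\perp$ be the tangential and normal parts of the gradient. The definition of $h$ gives
\begin{align*}
\int\rho\nabla g\cdot h\,d\mu_t&=-\int(\rho\Delta_Vg+\nabla^\top\rho\cdot\nabla^\top g)\,d\mu_t,\\
\int g\nabla\rho\cdot h\,d\mu_t&=\int(2g\nabla\rho\cdot h+g\Delta_V\rho+\nabla^\top\rho\cdot\nabla^\top g)\,d\mu_t .
\end{align*}
Moreover $\pa_t\rho+\Delta_V\rho=-|\nabla^\perp\rho|^2/\rho$. Put $Y=\nabla^\perp\rho/\rho-h$. Since $h$ and $f$ are normal, the right-hand side of \eqref{brakke} equals
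\[
\iint\big\{\rho\,(\pa_tg-\Delta_Vg+\nabla g\cdot f)+g\rho\,(Y\cdot f-|Y|^2)\big\}\,d\mu_t\,dt .
\]
As $Y\cdot f-|Y|^2\le a^2/4$, this proves \eqref{mono}.

The choice $g=e^{-a^2t/4}$ and the bound $|x-y|^j\rho_{(y,s)}(x,t)\le C_j(s-t)^{j/2}\rho_{(y,2s-t)}(x,t)$ give \eqref{moment}. Multiplying this $g$ by a cutoff gives a local bound for Gaussian integrals. For \eqref{mean}, apply \eqref{mono} with $\rho_{(y,s+\delta)}$ and $t_2=s$, and let $\delta\to0$. The bounds just obtained justify dominated convergence in $t$.
\end{proof}

\subsection{Compactness}
In \cite{ST,MR} the volume identity comes from the fact that $(v,1)$ is tangent to the space-time boundary of each grain. We use the following elementary form of this fact (compare \cite{ADHR}).

\begin{lemma}\label{l:tangent}
Let $\omega$ be a Radon measure on an open subset of $\R^d$, and let $X\in L^1_{\rm loc}(\omega;\R^d)$ be such that $\dv(X\omega)$ is a Radon measure. If $F$ has locally finite perimeter and $|\nabla\chi_F|\ll\omega$, then $X\cdot\nabla\chi_F=0$.
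\end{lemma}

\begin{proof}
Let $u\in C^1$ and $\phi\in C^1_c$. Test $\dv(X\omega)$ with $\phi\,\delta\arctan(u/\delta)$. As $\delta\to0$ these functions tend to zero uniformly, and their gradients converge boundedly to $\phi\nabla u\,1_{\{u=0\}}$. Hence $X\cdot\nabla u=0$ holds $\omega$-a.e.\ on $\{u=0\}$. By De Giorgi's structure theorem, $\pa^*F$ is covered up to a $|\nabla\chi_F|$-null set by countably many pieces of such level sets, on which $\nabla u$ is nonzero and parallel to $\nu_F$.
\end{proof}

For flows without pressure, part (1) of the next proposition is essentially known; see \cite{Ilm,Tas2}.

\begin{proposition}\label{p:comp}
Let $(\mu^k_t,\chi^k(t))$ be canonical flows in $M$ with pressures $p^k\to p$ in $L^1_{\rm loc}$. Suppose that their masses are locally bounded on bounded time intervals, uniformly in $k$. Then, along a subsequence, the following hold.
\begin{itemize}
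\item[(1)] There is a canonical flow $(\mu_t,\chi(t))$ with pressure $p$ such that $\mu^k_t\to\mu_t$ for every $t$, $\chi^k(t)\to\chi(t)$ in $L^1_{\rm loc}$ locally uniformly in $t$, and $V^k_t\,dt\to V_t\,dt$.
\item[(2)] Every compact subset of $O_i$ is contained in $O_i^k$ for all large $k$.
\item[(3)] If $M=\T$ and the flows are admissible, so is the limit.
\end{itemize}
\end{proposition}

\begin{proof}
(1) For $\phi\in C^1_c(M)$ and $t_1<t_2\le T$, \eqref{brakke} and Young's inequality give
\begin{equation}\label{semi}
\mu^k_t(\phi^2)\Big|_{t_1}^{t_2}+\frac12\int_{t_1}^{t_2}\!\!\int\phi^2|h^k|^2\,d\mu^k_t\,dt\le C(\phi,T)\,(t_2-t_1).
\end{equation}
By Helly's theorem we may assume that $\mu^k_t\to\mu_t$ for every $t$. By \eqref{transport} and \eqref{semi}, the maps $t\mapsto\chi^k(t)\in L^1_{\rm loc}$ are uniformly $\frac12$-H\"older on bounded intervals. So we may also assume that $\chi^k\to\chi$ as stated. Lower semicontinuity gives $\Per_{\chi(t)}\le\mu_t$.

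For a.e.\ $t$, Fatou's lemma provides a subsequence along which $\int|h^k|^2d\mu_t^k$ is locally bounded. By Allard's compactness theorem \cite{Allard}, along any such subsequence $V^k_t$ converges to an integral varifold $V_t$, which is determined by its weight $\mu_t$. The times $t\le T$ at which $\int\phi^2|h^k|^2d\mu^k_t>\Lambda$ have measure at most $C/\Lambda$. It follows that $V^k_t\,dt\to V_t\,dt$. Hence $h^k\mu^k\to h\mu$, with $h\in L^2_{\rm loc}(\mu)$. By \eqref{force}, also $f^k\mu^k\to f\mu$. Therefore $v^k\mu^k\to v\mu$, and $\iint\phi|v|^2d\mu$ is lower semicontinuous along the sequence.

By \eqref{brakke}, $\pa_t\mu^k+\dv(v^k\mu^k)\le\frac{a^2}4\mu^k$. This passes to the limit, so the space-time divergence of $(v,1)\mu$ is a Radon measure. From $|\pa_t\chi_i^k|\le|v^k|\mu^k$ and the $L^2$ bound we get $|\pa_t\chi_i|\ll\mu$. Also $|\nabla\chi_i|\le\mu$. Lemma \ref{l:tangent} now yields \eqref{transport}.

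To pass to the limit in \eqref{brakke}, write $-\phi\,h\cdot v=-\phi|v|^2+\phi f\cdot v$. Only the last term needs discussion. By \eqref{force} and \eqref{transport},
\[
\int\phi f^k\cdot v^k\,d\mu^k_t=\sum_ip_i^k(t)\,b_i^k(t),\qquad b^k_i(t):=\frac d{dt}\int\phi\chi^k_i\,dx-\int\pa_t\phi\,\chi^k_i\,dx .
\]
The functions $b_i^k$ are bounded in $L^2$, and they converge weakly to the corresponding expression for $\chi$. Since $p^k\to p$ strongly in $L^2_{\rm loc}$, the products converge.

(2) Let $(y,s)\in O_i$, and choose $\varrho$ with $B_{3\varrho}(y)\times[s-2\varrho^2,s+2\varrho^2]\subset O_i$. Choose $t_1\in(s-2\varrho^2,s-\varrho^2)$ with $\mu_{t_1}(B_{2\varrho}(y))=0$. Let $\eta$ be a cutoff equal to $1$ on $B_\varrho(y)$ and supported in $B_{2\varrho}(y)$. Suppose that the $k$-th flow has a flat point in $U:=\operatorname{int}B_{\varrho/2}(y)\times(s-\varrho^2/2,s+\varrho^2/2)$. Then \eqref{mean} with $g=e^{-a^2t/4}\eta$ gives
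\[
1\le C\mu^k_{t_1}(B_{2\varrho}(y))+C\mu^k\big(B_{2\varrho}(y)\times[t_1,s+\varrho^2]\big).
\]
The right-hand side tends to zero. So for large $k$ the measure $\mu^k$ vanishes on $U$, and $\chi^k$ is constant there. The constant is that of $\chi$, by convergence.

(3) Let $(C,Q,\beta)$ be a barrier for the limit with $\pa_{\rm par}K\subset O_i$. For a suitable constant $c$, the function $\beta^k(t)=\beta(t)+c\int_{t_1}^t|p^k-p|$ defines a barrier $K^k\subset K$ for the pressure $p^k$. By (2) and admissibility, $\operatorname{int}K^k\subset O^k_i$ for large $k$. Since $\beta^k\to\beta$ uniformly, $\operatorname{int}K\subset O_i$.
\end{proof}

\section{Existence of admissible flows: proof of Theorem \ref{t:exist}}\label{s:exist}

\subsection{Constant pressure}

\begin{proposition}\label{p:const}
For every constant $p\in[0,a]^N$ and every partition $\chi^0$ of $\T$ there is an admissible flow with pressure $p$ starting from $(\Per_{\chi^0},\chi^0)$.
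\end{proposition}

\begin{proof}
Let $z$ be the last coordinate on $\T\times\R$. For $0<\lambda\le1/(2a)$ put $w=e^{-z/\lambda}$. Among the partitions $F=(F_1,\dots,F_N)$ of $\T\times\R$ which equal $\chi^0$ on $\{z<0\}$, minimize
\[
J_\lambda(F):=\int_{\{z\ge0\}}w\,d\Per_F-\sum_ip_i\int_{F_i\cap\{z>0\}}w .
\]
A minimizer exists by compactness and lower semicontinuity in $BV_{\rm loc}$. Write $A=\Per_F$ and $P_0=\Per_{\chi^0}(\T)$, and define $f$ by $fA=-\sum_ip_i\nabla\chi_{F_i}$.

\smallskip
\emph{Step one: a translating flow.} Inner variations show that in $\{z>0\}$ the unit density varifold with weight $A$ has mean curvature $h$ given by
\begin{equation}\label{EL}
h+f=-e_z^\perp/\lambda .
\end{equation}
Let $(\boldsymbol\mu^\lambda_t,\boldsymbol\chi^\lambda(t))$ be the translate of $(A,F)$ by $-(t/\lambda)e_z$, restricted to $\T\times(0,\infty)$. This is a canonical flow with pressure $p$. Indeed, \eqref{transport} is immediate from \eqref{EL}. Equality holds in \eqref{brakke} because $\int\phi\,h\cdot e_z\,dA=-\int\nabla\phi\cdot e_z^\top\,dA$.

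\smallskip
\emph{Step two: mass bounds.} We compare $F$ with the cylinder over $\chi^0$. Integration by parts in $z$ gives
\[
\sum_ip_i\int_{\{z>0\}}w\,(\chi_{F_i}-\chi_i^0)=-\lambda\int_{\{z\ge0\}}w\,f\cdot e_z\,dA .
\]
Hence
\begin{equation}\label{cyl}
\int_{\{z\ge0\}}w\,dA\le\frac{\lambda P_0}{1-a\lambda}.
\end{equation}
Let $\sigma=|e_z^\perp|^2$, and let $z_\#$ denote push-forward to the $z$-axis. Test \eqref{EL} with fields $\xi(z)e_z$. This shows that $z_\#((1-\sigma)A)$ has a density $m\in BV_{\rm loc}(0,\infty)$, with
\[
m'=-z_\#\big((\sigma/\lambda+f\cdot e_z)A\big).
\]
Therefore $(wm)'=-z_\#\big(w(1/\lambda+f\cdot e_z)A\big)$. Since $wm$ is integrable, \eqref{cyl} gives $m(0^+)\le P_0\frac{1+a\lambda}{1-a\lambda}$. Moreover $|f\cdot e_z|\le a\sqrt\sigma\le\frac\sigma{2\lambda}+\frac{\lambda a^2}2$, so that
\[
m'\le-\frac1{4\lambda}z_\#(\sigma A)+\frac{\lambda a^2}2\,m .
\]
By Gronwall's lemma, for every $T>0$,
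\begin{equation}\label{slab}
m(z)\le P_0\,\frac{1+a\lambda}{1-a\lambda}\,e^{\lambda a^2z/2},\qquad\int_{\{0<z<T/\lambda\}}\sigma\,dA\le C(T)\,\lambda .
\end{equation}
Since $z_\#A=m\,dz+z_\#(\sigma A)$ on $(0,\infty)$, the translating flows have uniform local mass bounds.

\smallskip
\emph{Step three: the limit.} By Proposition \ref{p:comp}, along a sequence $\lambda\to0$ the translating flows converge to a canonical flow $(\boldsymbol\mu_t,\boldsymbol\chi(t))$ in $\T\times(0,\infty)$. Translating $\boldsymbol\mu_t^\lambda$ by $-ce_z$ gives $\boldsymbol\mu^\lambda_{t+\lambda c}$. By \eqref{semi}, it follows that $\boldsymbol\mu_t$ is invariant in $z$ for all but countably many $t$. In the same way $\boldsymbol\chi(t)=\chi(t)$ is independent of $z$ for every $t$.

Fix $0\le\eta\in C^\infty_c(0,\infty)$ with $\int\eta=1$, and put $\mu_t(\phi)=\boldsymbol\mu_t(\phi(x)\eta(z))$. For a.e.\ $t$ we have $\boldsymbol\mu_t=\mu_t\times dz$. Then $\mu_t$ is integral \cite[Section 8]{Ilm}, and the mean curvature of $\boldsymbol\mu_t$ is that of $\mu_t$. Testing with $\phi\eta$ shows that $(\mu_t,\chi(t))$ is a canonical flow in $\T$.

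For fixed $L$, \eqref{cyl} and \eqref{slab} give
\[
|\pa_z\chi_{F_i}|(\{0\le z\le L\})\le A(\{z=0\})+\int_{\{0<z\le L\}}\sqrt\sigma\,dA\to0 .
\]
Hence $\chi(0)=\chi^0$. So $\mu_0\ge\Per_{\chi^0}$, while \eqref{slab} gives $\mu_0(\T)\le P_0$. Thus $\mu_0=\Per_{\chi^0}$.

\smallskip
\emph{Step four: admissibility.} Let $(C,Q,\beta)$ be a barrier with $\pa_{\rm par}K\subset O_i$, and let $(x_*,t_*)\in\operatorname{int}K$. We mollify $\beta$, add a small positive increasing function, and let the result increase steeply near $t_2$. This gives a smooth $\tilde\beta>\beta$ which satisfies \eqref{barrier} strictly, such that the new barrier contains $(x_*,t_*)$ in its interior and is empty at time $t_2$. Put
\[
u(x,z)=x_{n+1}-Q(x')-\tilde\beta(\lambda(z-1)),\qquad D=C\times[1+t_1/\lambda,\,1+t_2/\lambda].
\]
Apply Proposition \ref{p:comp}(2) to the translating flows at height $z=1$. For small $\lambda$, it shows that a neighborhood of $\{u\ge0\}\cap\pa D$ is contained in $F_i$, up to a null set.

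For $c>0$ let $G=D\cap\{u>c\}$. The partition $F'$ with $F_i'=F_i\cup G$ and $F'_j=F_j\setminus G$ for $j\neq i$ is then a competitor. Let $\mathbf n=-\nabla u/|\nabla u|$. For a.e.\ $c$, the divergence theorem on $G\setminus F_i$ gives
\[
\int w\,d(\Per_{F'}-\Per_F)\le\int_{\{u=c\}\cap D\setminus F_i}w\,d\Ha^{n+1}-\int_{G\cap\pa^*F_i}w\,d\Ha^{n+1}\le\int_{G\setminus F_i}\dv(w\mathbf n).
\]
The volume term in $J_\lambda$ changes by at most $-\gamma_i\int_{G\setminus F_i}w$. By minimality,
\[
0\le\int_{G\setminus F_i}w\Big(\dv\frac{\nabla Q}{\sqrt{1+|\nabla Q|^2}}-\frac{\tilde\beta'}{\sqrt{1+|\nabla Q|^2}}-\gamma_i+O(\lambda^2)\Big).
\]
The integrand is negative for small $\lambda$. Hence $D\cap\{u>0\}\subset F_i$ up to a null set. So $\boldsymbol\mu^\lambda=0$ and $\boldsymbol\chi_i^\lambda=1$ on a fixed neighborhood of $(x_*,1,t_*)$. It follows that $(x_*,t_*)\in O_i$.
\end{proof}

\subsection{Random pressure}

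\begin{lemma}\label{l:join}
Follow an admissible flow up to a time $t_*$, and continue with an admissible flow which starts at $t_*$ from $(\Per_{\chi(t_*)},\chi(t_*))$. The resulting flow is admissible.
\end{lemma}

\begin{proof}
Definition \ref{d:can} holds because $\Per_{\chi(t_*)}\le\mu_{t_*}$. Let $K$ be a barrier with $\pa_{\rm par}K\subset O_i$. Only the case $t_1\le t_*<t_2$ needs an argument. By admissibility of the first flow, $\operatorname{int}K\cap\{t<t_*\}\subset O_i$. Hence $\chi_i(t_*)=1$ on the interior $U$ of the slice of $K$ at $t_*$, and $\Per_{\chi(t_*)}(U)=0$.

Apply \eqref{mean} to the second flow with $g=e^{-a^2t/4}$. It shows that no flat point lies near a given compact subset of $U$ for a short time after $t_*$. By continuity, $\chi_i=1$ there. Recall that a neighborhood of the lateral part of $\pa_{\rm par}K$ lies in $O_i$. So for any $\eta>0$ and all small $\delta>0$, the barrier given by $\beta+\eta$ on $[t_*+\delta,t_2]$ has its parabolic boundary in $O_i$. We use admissibility of the second flow, and let $\delta\to0$ and then $\eta\to0$. Since $\mu$ does not charge $\{t=t_*\}$, we get $\operatorname{int}K\subset O_i$.
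\end{proof}

\begin{proof}[Proof of Theorem \ref{t:exist}]
Define $p^m$ as in \eqref{noise}, but discard the levels above $m$ and round the points of $\Pi$ up to multiples of $2^{-m}$. Then $p^m$ is piecewise constant. Its restriction to $[0,t]$ is a function of $\Pi|_{(0,t]}$ with countably many possible values. Almost surely $\sum_k\tau_k\,\#(\Pi_k\cap(0,T])<\infty$ for every $T$, and so $p^m\to p$ in $L^1_{\rm loc}$.

For each partition and each constant pressure, fix a flow given by Proposition \ref{p:const}. Start from $\chi^0$ and restart at every jump of $p^m$. By Lemma \ref{l:join} this defines a random admissible flow $(\mu^m_t,\chi^m(t))$ with pressure $p^m$. Its restriction to $[0,t]$ is a measurable function of $\Pi|_{(0,t]}$.

Regard $\mu^m$ as a measure on $\T\times\R^+$, and $\chi^m$ as a continuous curve in $L^1$. By \eqref{mass} and Proposition \ref{p:comp}, the pairs $(\mu^m,\chi^m)$ lie in a fixed compact metric space. So a subsequence of $(\Pi,p^m,\mu^m,\chi^m)$ converges in law, and by Skorokhod's theorem we may assume that it converges almost surely on another probability space. In the limit the pressure is given by \eqref{noise}. By Proposition \ref{p:comp}, the limit is an admissible flow starting from $(\Per_{\chi^0},\chi^0)$. We take its left-continuous version.

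The $\sigma$-field $\mathcal F_t$ is generated by $\Pi|_{(0,t]}$, by $\chi|_{[0,t]}$, and by the integrals $\int\phi\,d\mu$ with $\phi\in C_c(\T\times[0,t))$. These functionals and $\Pi|_{(t,\infty)}$ are almost surely continuous for the convergence above. Hence the independence required in Definition \ref{d:sol} passes to the limit.
\end{proof}

\section{Collapse of multiplicities: proof of Theorem \ref{t:collapse}}\label{s:collapse}

Put $\mu_0=\|V\|$ and $r_k=\sqrt{t_k}$.

\smallskip
\emph{Step one: choice of the point.} We have $-h\cdot v\le-\frac12|v|^2+\frac{a^2}2$. For $\phi\in C^1(\T)$ define
\[
\mathfrak d^k_t(\phi):=\mu_0(\phi)-\mu^k_t(\phi)+\int_0^t\!\!\int\big(\nabla\phi\cdot v^k+\tfrac{a^2}2\phi\big)\,d\mu^k_s\,ds .
\]
By \eqref{brakke}, $\mathfrak d^k_t$ is a positive measure on $\T$, it is nondecreasing in $t$, and $\mathfrak d^k_t\ge\frac12\int_0^t|v^k|^2\mu^k_s\,ds$. Let $\mathfrak d^k=\mathfrak d^k_{t_k}$. By \eqref{hyp}, $\mathfrak d^k(\T)\to0$. Passing to a subsequence, we may assume $\sum_k\mathfrak d^k(\T)<\infty$.

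A ball of radius $r$ is covered by $C(n)$ balls of radius $r/2$. By Fubini's theorem, for small $r$,
\[
\int\frac{\mathfrak d^k(B_r(x))}{\mu_0(B_r(x))}\,d\mu_0(x)\le C(n)\,\mathfrak d^k(\T).
\]
We take $r=Rr_k$ and sum over $k$. For $\mu_0$-a.e.\ $x_0$ we obtain
\begin{equation}\label{nodiss}
r_k^{-n}\,\mathfrak d^k(B_{Rr_k}(x_0))\to0\qquad\text{for every }R>0 .
\end{equation}
Fix $x_0\in E_i^{(1)}\cup\pa^*E_i$ at which \eqref{nodiss} and \eqref{second} hold, and at which $V$ has a tangent plane $S=\{x_{n+1}=0\}$ of multiplicity $\theta\in\mathbb N$. We take $x_0=0$. If $x_0\in\pa^*E_i$, we may also assume that the blow-up of $E_i$ is $\{x_{n+1}>0\}$, and we set $\iota=1$. If $x_0\in E_i^{(1)}$, we set $\iota=0$. These requirements exclude only a $\mu_0$-null set. Since $\theta\ge1$, the theorem follows once we prove
\begin{equation}\label{goal}
\theta\le\iota .
\end{equation}

\smallskip
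\emph{Step two: the blow-up is static.} Lift the flows to $\R^{n+1}$, and rescale space by $1/r_k$ and time by $1/t_k$. We keep the notation $\mu^k_t,\chi^k,V^k_t,v^k,f^k$ for the rescaled objects. The rescaled pressure is $r_k\bar p^k$, where $\bar p^k(t)=p^k(t_kt)$. Thus $|f^k|\le ar_k$, and $\bar p^k\to ae_i$ in $L^1(0,1)$. Put
\[
w_k(x):=\frac{x_{n+1}}{r_k}-q(x'),\qquad\kappa:=\Delta q .
\]
The function $w_k$ is the height above the graph of $q$ in the original variables, divided by $t_k$.

The quantities $\mu_0^k(B_R)$ and $\int_{B_R}|w_k|\,d\mu^k_0$ are bounded by a polynomial in $R$, independently of $k$. The second tends to zero for each $R$, by \eqref{second}. Using \eqref{moment} we obtain, uniformly for $|y|\le R$, $1/R\le s\le3$ and $0\le t<s$,
\begin{equation}\label{F}
\int|w_k|\,\rho_{(y,s)}\,d\mu^k_0\to0,\qquad\int(1+|x|)^2\rho_{(y,s)}\,d\mu^k_t\le C(R).
\end{equation}
By \eqref{moment} the masses are locally bounded, so Proposition \ref{p:comp} applies. By \eqref{nodiss}, $\int_0^1\int_{B_R}|v^k|^2d\mu^k_t\,dt\to0$. The definition of $\mathfrak d^k_t$ and \eqref{nodiss} then give $\mu^k_t(\phi)-\mu^k_0(\phi)\to0$ for $t\le1$ and $\phi\in C^1_c$. Likewise \eqref{transport} gives $\chi^k(t)-\chi^k(0)\to0$ in $L^1_{\rm loc}$. Hence, on $[0,1]$,
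\begin{equation}\label{static}
V^k_t\,dt\to\mathbf{var}(S,\theta)\,dt,\qquad\chi^k_i(t)\to\chi^\infty ,
\end{equation}
where $\chi^\infty=1_{\{x_{n+1}>0\}}$ if $\iota=1$, and $\chi^\infty\equiv1$ if $\iota=0$.

\smallskip
\emph{Step three: a rough height bound.} For $\eta\in(0,1)$ let $\Psi\ge0$ be a smooth, convex, nondecreasing function with $\Psi(\tau)=\tau+\eta$ for $\tau\ge-\eta/2$. Then $0\le\Psi'\le1$ and $\tau\le\Psi(\tau)\le|\tau|+\eta$. Let $L=n\|\nabla^2q\|+a$ and $g=\Psi(w_k-Lt)$. We apply Lemma \ref{l:mono}, with $ar_k$ in place of $a$. By convexity, for $t\le3$,
\[
\mathcal Lg\le\Psi'\cdot\big(-L+\Delta_Vq+f^k_{n+1}/r_k\big)+Cr_k(1+|x|)^2\le Cr_k(1+|x|)^2 .
\]
We use \eqref{mean} and \eqref{F}, and let $\eta\to0$. Since flat points are dense in the support, for every $R$ we get
\begin{equation}\label{rough}
w_k\le Lt+o(1)\qquad\text{uniformly on }\spt\mu^k\cap\big(B_R\times[1/R,2]\big).
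\end{equation}
Fix $\delta>0$. In any fixed cylinder and for $\delta<t<2$, the region $\{w_k>Lt+\delta\}$ is connected. By \eqref{rough} it does not meet $\spt\mu^k$ when $k$ is large. So $\chi^k$ is constant there, and by \eqref{static} the region lies in $O^k_i$.

\smallskip
\emph{Step four: the grain $E_i$ advances at full speed.} We claim that for every $R_0$,
\begin{equation}\label{sharp}
w_k\le(\kappa-a)t+o(1)\qquad\text{uniformly on }\spt\mu^k\cap\big(B_{R_0}\times(1/R_0,1)\big).
\end{equation}
Fix $\eta\in(0,1)$, and put $\bar\gamma^k=\bar p_i^k-\max_{j\ne i}\bar p^k_j$. Then $\bar\gamma^k\to a$ in $L^1(0,1)$. For $t\in[\eta,1]$ define
\[
b_k(t):=(L+1)\eta+\int_\eta^t\big(\kappa+(2n+1)\eta-\bar\gamma^k\big)\,ds .
\]
We have $|b_k|\le b_*$, with $b_*$ independent of $k$ and $\eta$. Choose $R>R_0$ with $\eta R^2\ge b_*+L+1$, and let
\[
C=\{|x'|\le R,\ |x_{n+1}|\le R\},\qquad Q=r_k\big(q+\eta|x'|^2\big),\qquad\beta=r_kb_k .
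\]
The left-hand side of \eqref{barrier} is $r_k(\kappa+(2n+1)\eta-\bar\gamma^k)+O(r_k^3)$. The right-hand side is $r_k(\kappa+2n\eta-\bar\gamma^k)+O(r_k^3)$. So for large $k$ we have a barrier, and its cylinder is small in the original variables. It is the set
\[
K=\{(x,t)\in C\times[\eta,1]:w_k\ge\eta|x'|^2+b_k(t)\}.
\]
At $t=\eta$ we have $w_k\ge(L+1)\eta$ on $K$. Where $|x'|=R$ we have $w_k\ge L+1$ on $K$. On the top of $C$ we have $w_k\to+\infty$, and $K$ does not meet the bottom. Thus $w_k\ge Lt+\eta$ on $\pa_{\rm par}K$. By Step three, $\pa_{\rm par}K\subset O^k_i$.

Admissibility now shows that $w_k\le\eta|x'|^2+b_k(t)$ on $\spt\mu^k\cap(B_{R_0}\times(\eta,1))$. Finally $b_k(t)=(\kappa-a)t+O(\eta)+o(1)$. Since $\eta$ is arbitrary, \eqref{sharp} follows.

\smallskip
\emph{Step five: the stack cannot follow.} Let $\ell_k=(\kappa-a)t-w_k$. Apply \eqref{mono} on $[0,1]$ with $g=\Psi(\ell_k)$ and $\rho=\rho_{(0,2)}$. We drop the nonnegative term at $t=1$. By the convexity of $\Psi$ and \eqref{F},
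\begin{equation}\label{momentum}
0\le\int(|w_k|+\eta)\rho\,d\mu^k_0+\int_0^1\!\!\int\rho\,\Psi'(\ell_k)\Big(\kappa-a-\Delta_Vq-\frac{f^k_{n+1}}{r_k}\Big)d\mu^k_t\,dt+O(r_k).
\end{equation}
The expression in the large parentheses is bounded. By \eqref{sharp}, $\Psi'(\ell_k)=1$ on $\spt\mu^k\cap(B_{R_0}\times(1/R_0,1))$ for large $k$. By \eqref{F}, the rest of $\R^{n+1}\times(0,1)$ has $\rho\mu^k$-measure at most $C/R_0$. So we may replace $\Psi'(\ell_k)$ by $1$, with an error which tends to zero.

We have $\int_S\rho\,d\Ha^n=1$ at every time, and the trace of $\nabla^2q$ on $S$ is $\kappa$. By \eqref{static} and \eqref{F},
\[
\int(|w_k|+\eta)\rho\,d\mu^k_0\to\eta\theta,\qquad\int_0^1\!\!\int\rho\,(\kappa-a-\Delta_Vq)\,d\mu^k_t\,dt\to-a\theta .
\]
By \eqref{force} and \eqref{static},
\[
-\int_0^1\!\!\int\rho\,\frac{f^k_{n+1}}{r_k}\,d\mu^k_t\,dt=-\sum_j\int_0^1\bar p^k_j\int\chi^k_j\,\pa_{n+1}\rho\,dx\,dt\ \to\ -a\int_0^1\!\!\int\chi^\infty\pa_{n+1}\rho\,dx\,dt=a\iota .
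\]
Thus \eqref{momentum} gives $0\le\eta\theta-a\theta+a\iota$. Letting $\eta\to0$ proves \eqref{goal}. \qed

\section{Unit density: proof of Theorem \ref{t:unit} and Corollary \ref{c:BV}}\label{s:unit}

\begin{proof}[Proof of Theorem \ref{t:unit}]
\emph{Step one: clean pulses.} Put $\delta_k=4\sum_{j>k}j\tau_j$. Call a point $T\in\Pi_k$ \emph{clean} if
\[
\Pi_k\cap(T,T+\tau_k]=\emptyset\qquad\text{and}\qquad\sum_{j>k}\tau_j\,\#\big(\Pi_j\cap(T,T+\tau_k]\big)\le\delta_k\tau_k .
\]
This depends only on the noise after $T$. The points of $\Pi_k$, listed in increasing order, are stopping times. By Definition \ref{d:sol} and the strong Markov property, the noise after $T$ is independent of $\mathcal F_T$ and is a shifted copy of $\Pi$. The first condition fails with probability at most $k\tau_k\le\frac14$. The second fails with probability at most $\frac14$, by Markov's inequality. So $T$ is clean with conditional probability at least $\frac12$.

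Pulses of higher level which began by time $T$ have ended by time $T+\tau_{k+1}$. Hence, if $T$ is clean,
\begin{equation}\label{clean}
\frac1{\tau_k}\int_T^{T+\tau_k}|p-ae_{i(k)}|\,dt\le c_k:=2a\Big(\delta_k+\frac{\tau_{k+1}}{\tau_k}\Big).
\end{equation}
Note that $c_k\to0$.

\smallskip
\emph{Step two: the cost of a pulse.} For a pair $Z=(\omega,\chi)$ of a finite measure and a partition, define
\[
D_k(Z):=\inf\big\{\omega(\T)-e^{-a^2\tau_k/4}\tilde\mu_{\tau_k}(\T)\big\}\in[0,\infty].
\]
The infimum is over all admissible flows $(\tilde\mu_t,\tilde\chi(t))$ which start from $Z$ and whose pressure $\tilde p$ satisfies \eqref{clean} with $T=0$. By Proposition \ref{p:comp}, the triples $(Z,\tilde p,\tilde\mu_{\tau_k}(\T))$ which arise in this way form a closed subset of a Polish space. So the sets $\{D_k<c\}$ are analytic, and $D_k$ is universally measurable.

Let $Z_t=(\mu_t,\chi(t))$, and fix $t_0>0$. If $T\in\Pi_k$ is clean, the solution after time $T$ is a competitor in the definition of $D_k(Z_T)$. Thus
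\[
D_k(Z_T)\le e^{a^2T/4}\big(\mathcal M(T)-\mathcal M(T+\tau_k)\big).
\]
The intervals $[T,T+\tau_k]$ of distinct clean points of $\Pi_k$ are disjoint. By \eqref{mass},
\begin{equation}\label{budget}
\sum_{T\in\Pi_k\cap(0,t_0],\ T\text{ clean}}D_k(Z_T)\le e^{a^2t_0/4}\mu_0(\T).
\end{equation}

\smallskip
\emph{Step three: Poisson sampling.} The process $Z_t$ is adapted and left-continuous, hence predictable. The compensator of $\Pi_k$ with respect to $(\mathcal F_t)$ is $k\,dt$. So, for every Borel function $\Phi\ge0$,
\[
\mathbb E\sum_{T\in\Pi_k\cap(0,t_0]}\Phi(Z_T)=k\,\mathbb E\int_0^{t_0}\Phi(Z_t)\,dt .
\]
This is an identity between two finite Borel measures, so it extends to universally measurable $\Phi$. We take $\Phi=D_k$. By Step one and \eqref{budget},
\begin{equation}\label{sample}
\mathbb E\int_0^{t_0}D_k(Z_t)\,dt\le\frac2k\,e^{a^2t_0/4}\mu_0(\T).
\end{equation}
By Fatou's lemma, almost surely, for a.e.\ $t$ and for every $i$,
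\[
\liminf_{k\to\infty,\ i(k)=i}D_k(Z_t)=0 .
\]
Fix such a $t$ at which, in addition, $\mu_t$ is an integral varifold with $h\in L^2(\mu_t)$. For each $i$, the definition of $D_k$ provides a sequence of admissible flows starting from $Z_t$ which satisfies \eqref{hyp}. By Theorem \ref{t:collapse}, $\mu_t$ agrees with $\Per_{\chi(t)}$ on $E_i(t)^{(1)}\cup\pa^*E_i(t)$. These sets cover $\Ha^n$-almost all of $\T$, and $\mu_t\ll\Ha^n$. Hence $\mu_t=\Per_{\chi(t)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:BV}]
Once $\mu_t=\Per_{\chi(t)}$, the identity in (1) is the definition of the mean curvature $h=v-f$. For (2), use \eqref{brakke} with $\phi=1$. We have $-h\cdot v=-|v|^2+f\cdot v$, and $\int f\cdot v\,d\mu_t=\sum_ip_i\frac d{dt}|E_i(t)|$ by \eqref{transport}. It remains to recall that $\Per_{\chi(t_2)}\le\mu_{t_2}$.

For (3) we use the partial regularity theorem of Kasai and Tonegawa \cite[Theorem 3.2]{KT}. It gives the stated conclusion for any flow which has unit density at a.e.\ time, has locally bounded density ratios, and satisfies \eqref{brakke} with a bounded forcing term. The density ratios are bounded at positive times by \eqref{moment}.
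\end{proof}

\section{Final remarks}\label{s:final}

\subsection{On the hypotheses}
Theorem \ref{t:unit} places no restriction on $\mu_0$, so the noise also removes multiplicities which are present initially. In this form it needs both admissibility and the noise. Take $\chi\equiv e_1$ and $\mu_t=2\Ha^n\mres\{x_{n+1}=0\}$. This is a canonical flow for every pressure, and it is admissible for $p\equiv0$.

If $p\equiv ae_i$, Theorem \ref{t:collapse} applies to any admissible flow at almost every time, since $t\mapsto\mu_t(\T)$ is continuous off a countable set. So, with no randomness at all, the favored grain has no interior boundary of positive area, and its reduced boundary has multiplicity one.

\subsection{On the convergence of energies}
Consider a non-anticipating approximation scheme for \eqref{law} with the pressure \eqref{noise}. Suppose that its phases and energy measures converge in law to an admissible flow. Theorem \ref{t:unit} then says that the limit energy is the perimeter of the limit partition, which is the hypothesis of \cite{LS,LO,LauxSimon}. This applies to the approximations of Section \ref{s:exist}. We have not checked admissibility of the limit for the schemes in those papers.

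\subsection{The limit of vanishing pressure}
Choosing one realization of the noise gives a deterministic statement. For every partition and every $a,t_0,\eps>0$, there is a pressure bounded by $a$, and zero on $[0,t_0]$ outside a set of measure less than $\eps$, for which a global unit density canonical flow exists. By Proposition \ref{p:comp}, as $a\to0$ a subsequence of these flows converges to a canonical Brakke flow with $p\equiv0$. Unit density is not a closed condition, and \eqref{sample} gives no information on this limit. Whether every multi-phase datum admits a unit density canonical flow with no pressure is left open.

\end{document}
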